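\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem*{Proposition}{Proposition}
\newtheorem*{Lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{{\rm(\theenumi)}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Jord}{Jord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\pr}{pr}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sH}{\mathsf H}
\newcommand{\tH}{\widetilde{\mathsf H}}
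\newcommand{\sZ}{\mathsf Z}
\newcommand{\sV}{\mathsf V}
\newcommand{\sN}{\mathsf N}
\newcommand{\sG}{\mathsf G}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sff}{\mathsf f}
\newcommand{\se}{\mathsf e}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\vs}{\varsigma}
\newcommand{\cT}{\mathcal T}
\newcommand{\leg}[1]{\bigl(\tfrac{#1}{p}\bigr)}

\begin{document}

\title[The exact Jordan set]{The exact Jordan set of a cuspidal representation of a classical group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symplectic, special orthogonal or unitary group over a nonarchimedean local field of odd residual characteristic. For symplectic $G$, Blondel, Henniart and Stevens read off the Jordan blocks of a cuspidal representation from its type, up to an unramified twist in each block. We remove this ambiguity for every cuspidal representation, and we treat the three families of groups together. Where parity does not decide between two twists, we identify the right one by a formula involving a Weil index and the character values of the type at reflections and transvections. For quasi-split $G$, in any characteristic, this determines the Langlands parameter. The main tool is a positivity property of Casselman's pairing, which lets us treat the two generators of the Hecke algebra of a cover separately.
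\end{abstract}

\maketitle

\section*{Introduction}

\subsection{}
Let $F$ be a nonarchimedean local field of odd residual characteristic $p$, let $G$ be a symplectic, special orthogonal or unitary group acting on an $F$-vector space $V$, and let $\pi$ be a cuspidal representation of $G$. To each self-dual cuspidal representation $\rho$ of a general linear group is attached the real number $s_\pi(\rho)\ge0$ at which $\rho|\det|^s\rtimes\pi$ reduces. The \emph{Jordan set} of $\pi$ is
\[
\Jord(\pi)=\{(\rho,j)\mid j\in\mathbb Z_{\ge 1},\ 2s_\pi(\rho)-1-j\in2\mathbb Z_{\ge0}\}.
\]
For quasi-split $G$ it lists the irreducible constituents of the Langlands parameter of $\pi$, by work of M\oe glin \cite{Mo} and, in positive characteristic, of Gan and Lomel\'i \cite{GL}. On the other hand, Stevens \cite{S5} showed that $\pi$ is induced from an explicit type $(J,\lambda)$. The problem is to compute $\Jord(\pi)$ from $(J,\lambda)$.

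\subsection{}
The inertial class of $\rho$ has exactly one other self-dual member $\rho'$. For symplectic $G$, Blondel, Henniart and Stevens \cite{BHS} gave an algorithm for the \emph{unordered} pair $\{s_\pi(\rho),s_\pi(\rho')\}$. It involves certain signature characters, which they did not evaluate. If $\rho$ and $\rho'$ have opposite parities, M\oe glin's results tell us which number belongs to which representation. The remaining inertial classes, which we call \emph{exceptional}, were left undecided. They are not rare: the parameter of every cuspidal representation of a symplectic group involves one.

The ambiguity has since been removed for particular families: by Blondel and Tam \cite{BT} for strongly ramified representations of ramified unitary groups, by Blondel, Henniart and Stevens \cite{BHS2,BHS3} for simple cuspidal representations of symplectic groups, and by Tam \cite{Ta} for epipelagic representations of all classical groups. In depth zero, Lust and Stevens \cite{LS} determine the parameter up to at most two unramified quadratic characters. For tamely constructed representations there are also Oi's comparison of the correspondences of Arthur and Kaletha in the toral case \cite{Oi}, and Cotner and Feng's computation of Fargues--Scholze parameters on inertia \cite{CF}.

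\subsection{}
We solve the problem with no hypothesis on $\pi$. The type of $\pi$ determines endo-classes $\Theta_0,\dots,\Theta_l$, with $\Theta_0$ trivial. To each $\Theta_i$ it attaches two finite classical groups, indexed below by symbols $w_0$ and $w_1$. For $\rho$ in an exceptional class we put $z(\rho)=\varepsilon(\frac12,\rho,\psi)^{-1}$ if $\rho$ has positive depth. Otherwise $\rho$ is a character, and $z(\rho)$ is its value at a fixed uniformizer. In both cases $z(\rho')=-z(\rho)$.

\begin{Theorem}[\ref{main}~Theorem]
Only representations of endo-class $\Theta_i^2$, for some $i$, occur in $\Jord(\pi)$. For a self-dual $\rho$ of this endo-class there are explicit numbers $a_{w_0},a_{w_1}\ge0$ such that
\[
\{s_\pi(\rho),s_\pi(\rho')\}=\bigl\{\tfrac12(a_{w_0}+a_{w_1}),\ \tfrac12|a_{w_0}-a_{w_1}|\bigr\}.
\]
If the class is not exceptional, exactly one of these two numbers is an integer. If it is exceptional and the two numbers differ, the larger one is $s_\pi(\rho)$ if and only if
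\[
z(\rho)=\Gamma_{w_1}/\Gamma_{w_0}.
\]
\end{Theorem}

For a finite orthogonal group, $\Gamma_w$ is the sign of a weighted sum of the character of $\lambda$ over reflections. For a finite symplectic group, it is the phase of a similar sum over transvections, divided by the Weil index of an explicit quadratic form.

For quasi-split $G$ the theorem gives the Langlands parameter of $\pi$ without ambiguity (\ref{parameter}~Corollary). It also extends to orthogonal and unitary groups the description in \cite{BHS} of the restriction of the parameter to wild inertia (\ref{wild}~Corollary).

\subsection{}
As in \cite{BHS}, we start from the covers of Miyauchi and Stevens \cite{MS} and from Blondel's analysis of their Hecke algebras \cite{Bl}. The principle that $\rho$ and $\rho'$ are distinguished by the product of two suitably normalized generators goes back to Blasco and Blondel \cite{BB}. It underlies \cite{BT,BHS2,Ta}, where the generators are evaluated by direct computation, and quadratic Gauss sums appear. That root numbers can settle the ambiguity for simple cuspidal representations was observed in \cite{BHS2}.

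We do not compute inside a single cover. Each generator is simplest on a compact open subgroup adapted to it, where it factors as a Heisenberg part times a finite reductive part. Casselman's pairing on a discrete series representation shows that passing from one such subgroup to the other introduces only a positive constant (\ref{positivity}~Proposition). The Heisenberg part is then found from a trace, and it is a Weil index. The same computation evaluates the signature characters of \cite{BHS} (\ref{signature}~Proposition). The finite Weil representation was brought to bear on these characters in \cite{Bl}; see \cite{FK} for its role in the tame theory.

\subsection*{A remark on the hypotheses}
The characteristic of $F$ is arbitrary, and \ref{main}~Theorem does not require $G$ to be quasi-split. That hypothesis enters only through M\oe glin's criterion, which we use to pass to parameters and to separate $\rho$ from $\rho'$ in the non-exceptional classes. We do not treat $p=2$, and we do not determine the position of $\pi$ inside its $L$-packet.

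\subsection*{Structure of the paper}
Section~\ref{sec:types} attaches invariants to a cuspidal type, and Section~\ref{sec:main} states the main theorem. Section~\ref{sec:covers} recalls the results we need on covers and proves the positivity property. We evaluate the signature characters in Section~\ref{sec:sign} and treat the exceptional classes in Section~\ref{sec:exc}. Section~\ref{sec:LLC} draws the consequences for Langlands parameters and gives examples.

\section*{Notation}

Let $F/F_\circ$ be an extension of degree at most two, with Galois involution $x\mapsto\bar x$. We write $\fo_F,\fp_F,v_F$ for the ring of integers, its maximal ideal and the valuation, and similarly for extensions. We fix an additive character $\psi$ of $F$ which is invariant under the involution, and trivial on $\fp_F$ but not on $\fo_F$. It is used to define both semisimple characters and root numbers.

The space $V\ne0$ carries a nondegenerate $\epsilon$-hermitian form $h$, linear in the first variable, whose adjoint involution is also written with a bar. Its isometry group is $G^+$. We put $G=G^+$ except in the orthogonal case, where $G$ is the special orthogonal group. We exclude $\mathrm{SO}(1,1)$.

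Representations are smooth and complex, and cuspidal ones are irreducible. \emph{Self-dual} means conjugate self-dual when $F\ne F_\circ$. We put $\nu=|\det|_F$. For $a,b\in\mathbb C^\times$ we write $\ph(a)=a/|a|$, and $a\sim b$ if $\ph(a)=\ph(b)$. Paragraph numbers for \cite{BHS} are those of the arXiv version of April 2017.

\section{Cuspidal types and their invariants}\label{sec:types}

\subsection{}\label{strata}
Let $[\Lambda,-,0,\beta]$ be a skew semisimple stratum, with splitting $V=\perp_{i=0}^lV^i$ and components $\beta^i$. We arrange that $\beta^0=0$, allowing $V^0=0$. Let $B$ be the centralizer of $\beta$ in $\End_F(V)$, let $\fb_0$ be the order defined by $\Lambda$ in $B$, and let $\fb_1$ be its radical.

The stratum gives lattices $\fH^1\subseteq\fJ^1$ in $\End_F(V)$ and groups $H^1\subseteq J^1\subseteq J\subseteq J^+$, where $J^+=(\fb_0^\times\cap G^+)J^1$ and $J=J^+\cap G$. Let $\theta$ be a skew semisimple character of $H^1$, and let $\eta$ be the irreducible representation of $J^1$ containing it. We need three facts from \cite[\S3]{S4}. For simple strata they are in \cite[\S3]{BK}, and for the third see also \cite[Lemma~3.11]{KS}.

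\begin{itemize}
\item[(A)] The lattices $\fH^1,\fJ^1$ are $\fb_0$-bimodules, stable under the involution. Both meet $B$ in $\fb_1$, and $\fJ^1\fJ^1\subseteq\fH^1$. So $\tH=\fJ^1/\fH^1$ is a bimodule over $\fb_0/\fb_1$, and $1+x\mapsto x$ identifies $\sH=J^1/H^1$ with its skew part.
\item[(B)] The pairing $\langle g,g'\rangle=\theta(gg'g^{-1}g'^{-1})$ on $\sH$ is nondegenerate, and $\langle1+x,1+y\rangle=\psi(\tr\beta[x,y])$.
\item[(C)] An element $x\in\End_F(V)$ satisfies $\psi(\tr y[\beta,x])=1$ for all $y\in\fH^1$ if and only if $x\in B+\fJ^1$.
\end{itemize}
Fact (C) is the exactness of the usual sequence $\fJ^1\to(\fH^1)^*\to\fb_0$.

\subsection{}\label{types}
Suppose that $\fb_0$ is a maximal self-dual order. A \emph{beta-extension} is an extension of $\eta$ to $J^+$ whose restriction to a pro-$p$ Sylow subgroup is intertwined by $B\cap G^+$. Beta-extensions exist, and they are permuted simply transitively by the characters of $J^+/J^1$ of order prime to $p$ \cite[Theorem~4.1]{S5}. As $\dim\eta$ is a power of $p$, exactly one of them has determinant of $p$-power order. Following \cite[1.8]{BHS} we call it \emph{$p$-primary}, and we denote it by $\kappa$. The same definition applies in general linear groups.

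We now fix a cuspidal representation $\pi$ of $G$. By \cite{S5,MS} we can write
\[
\pi=\cInd_J^G\lambda,\qquad\lambda=\kappa\otimes\tau,
\]
for a stratum as above and a cuspidal representation $\tau$ of $J/J^1$. Here $B\cap G$ has compact centre and $\Lambda$ defines a maximal parahoric subgroup of it. For $i>0$, let $\Theta_i$ be the endo-class of the self-dual simple character that lifts the $i$th component of $\theta$. Let $\Theta_0$ be the trivial endo-class. These endo-classes are distinct and depend only on $\pi$ \cite{KSS}.

Suppose that $G$ is special orthogonal. If $\pi$ does not extend to $G^+$, then $\xi\nu^s\rtimes\pi$ is irreducible for every character $\xi$ of $F^\times$ and every $s$. Such $\xi$ do not occur in $\Jord(\pi)$, and we exclude them from the discussion. If $\pi$ does extend, then $J^+\ne J$ and $\lambda$ extends to $J^+$, because the intertwining of $\lambda$ in $G^+$ lies in $J^+$ (see \cite[\S6]{S5}). In that case we fix an extension of $\tau$, hence of $\lambda$, and keep the same names for them.

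\subsection{}\label{residual}
Fix $i$. Put $E=F[\beta^i]$, and let $E_\circ$ be the fixed field of the involution on $E$. Let $k$ and $k_\circ$ be their residue fields, $q_E=|k|$, and $\omega$ the quadratic character of $k^\times$. Define an $F$-linear form $\ell$ on $E$ by $\ell(1)=1$ and $\ell((\beta^i)^j)=0$ for $0<j<[E:F]$. It commutes with the involution, so $h=\ell\circ f$ on $V^i$ for a unique $\epsilon$-hermitian form $f$ over $E$.

For $w\in E^\times$ put $\vs_w=\epsilon\bar w/w$. We call $w$ \emph{admissible} if $\vs_w=\pm1$ and, when $k\ne k_\circ$, if moreover $\vs_w=-1$. The form $w^{-1}f$ is then $\vs_w$-hermitian. For a lattice $L$ in $V^i$ put $L^\#=\{x\mid w^{-1}f(x,L)\subseteq\fp_E\}$. Exactly one lattice $L_w$ of $\Lambda\cap V^i$ satisfies $\fp_EL_w\subseteq L_w^\#\subseteq L_w$.

On $\sV_w=L_w/L_w^\#$, the form $w^{-1}f$ induces a nondegenerate form $\sff$, whose isometry group we denote by $\sG_w$. This group is unitary if $k\ne k_\circ$. Otherwise it is symplectic if $\vs_w=-1$ and orthogonal if $\vs_w=1$. By the conditions in \ref{types}, $\sV_w$ is never an orthogonal hyperbolic plane.

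We fix admissible elements $w_0,w_1$ whose valuations have opposite parities. The choice is free if $k\ne k_\circ$. If $k=k_\circ$ we take
\[
w_0=1,\qquad w_1=\delta=\begin{cases}2\beta^i&\text{if }i>0,\\ \text{a uniformizer of $F$ with }\bar\delta=\pm\delta&\text{if }i=0.\end{cases}
\]
In the first case $E/E_\circ$ is ramified quadratic and $\bar\delta=-\delta$, so $v_E(\delta)$ is indeed odd. The group $J^+/J^1$ is the product over $i$ of the groups $\sG_{w_0}\times\sG_{w_1}$.

\subsection{}\label{weil}
Extend $h$ to $V\otimes_FE$ by $h(v\otimes a,v'\otimes b)=h(v,v')a\bar b$, and put
\[
\Phi(x,y)=h\bigl((\beta\otimes1-1\otimes\beta^i)x,\,y\bigr).
\]
This form is $(-\epsilon)$-hermitian over $E$, and its radical has dimension $\dim_EV^i$. We regard it as a nondegenerate form on the quotient $\mathcal V$ by the radical, so that $\rk\Phi=\dim_FV-\dim_EV^i$.

Let $w$ be admissible with $\vs_w=-1$. Then $\bar w\Phi$ is hermitian, and
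\[
Q_w(x)=\ell(\bar w\Phi(x,x))
\]
is a nondegenerate quadratic form over $F_\circ$. Let $\gamma_w$ be the Weil index of $\psi\circ Q_w$ \cite{We}. For an $\fo_E$-lattice $L$ in $\mathcal V$, put $L^\perp=\{x\mid\psi(\ell(\bar w\Phi(x,L)))=1\}$. Whenever $L\subseteq L^\perp$ we have
\begin{equation}\label{eq:gauss}
\gamma_w\sim\sum_{x\in L^\perp/L}\psi(Q_w(x)).
\end{equation}
If $E\ne E_\circ$, diagonalizing $\bar w\Phi$ gives
\begin{equation}\label{eq:gamma}
\gamma_w=\gamma_E^{\rk\Phi}\,\omega_{E/E_\circ}(\det\bar w\Phi),
\end{equation}
where $\gamma_E$ is the Weil index of $\psi\circ\ell\circ N_{E/E_\circ}$ and $\omega_{E/E_\circ}$ is the norm residue character.

Let $\fp_E^c$ be the largest fractional ideal on which $\psi\circ\ell$ is trivial. The length of $L^\perp/L$ has the parity of
\[
d_w=c\rk\Phi+v_E(\det\bar w\Phi).
\]
If $E/E_\circ$ is ramified quadratic then $c$ is odd, so $d_w\equiv\rk\Phi\pmod 2$. Finally, for any admissible $w$, define a character of $k^\times$ by
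\[
\mu_w=\omega^{d_w}\ \text{ if }\vs_w=-1,\qquad\mu_w=1\ \text{ if }\vs_w=1.
\]

\section{Jordan blocks}\label{sec:main}

\subsection{}\label{classes}
Keep $i$ fixed, and let $\rho$ be a self-dual cuspidal representation of endo-class $\Theta_i^2$. It is a representation of $\GL_F(W)$ with $W=E^m$, for some $m$. It contains a maximal simple type
\[
(\tilde J,\tilde\lambda),\qquad\tilde\lambda=\tilde\kappa\otimes\tilde\tau.
\]
The underlying simple character $\tilde\theta$, attached to $2\beta^i$, is the transfer of the square of the lift of the $i$th component of $\theta$. The beta-extension $\tilde\kappa$ is $p$-primary, and $\tilde\tau$ is a self-dual cuspidal representation of $\GL_m(k)$. Each such $\tilde\tau$ corresponds to one inertial class, with two self-dual members $\rho$ and $\rho'$ (compare \cite[4.1]{BHS}). The integer $m$ is odd if $k\ne k_\circ$, and is $1$ or even if $k=k_\circ$.

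We call the class \emph{exceptional} if $k=k_\circ$ and $m=1$. Then $\tilde\tau$ is a character $\chi\in\{1,\omega\}$, and we put
\[
z(\rho)=\begin{cases}\varepsilon(\frac12,\rho,\psi)^{-1}&\text{if }i>0,\\ \rho(\delta)&\text{if }i=0.\end{cases}
\]
We will see in \ref{root} that $z(\rho')=-z(\rho)$.

\subsection{}\label{aw}
Let $w\in\{w_0,w_1\}$. Suppose first that the class is not exceptional. We use the conventions of \cite[\S7]{LS}, recalled in \cite[5.5]{BHS}. The cuspidal representation $\tilde\tau\otimes(\mu_w\circ\det)$ corresponds to an irreducible self-dual polynomial. An irreducible component of the restriction of $\tau$ to the identity component of $\sG_w$ lies in the Lusztig series of a semisimple element. Our polynomial divides the characteristic polynomial of that element with multiplicity $\frac12b_w(b_w+1)$, for an integer $b_w\ge0$. We put
\[
a_w=b_w+\tfrac12.
\]

\subsection{}\label{Sw}
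Suppose now that the class is exceptional. For $x\in\sV_w$ and $y\in k^\times$ with $\sff(x,x)+(1+\vs_w)y=0$, put
\[
g_{x,y}(v)=v+y^{-1}\sff(x,v)x.
\]
If $\vs_w=-1$, the condition on $(x,y)$ is empty and $g_{x,y}$ is a transvection or the identity. If $\vs_w=1$, then $y=-\frac12\sff(x,x)$ and $g_{x,y}$ is the reflection in $x$. Summing over these pairs, put
\[
S_w=\sum_{x,y}(\chi\mu_w)(y)\,\frac{\tr\tau(g_{x,y})}{\dim\tau}.
\]
Let $N_w=q_E|\sV_w|$ if $\vs_w=-1$, and $N_w=|\sV_w|$ if $\vs_w=1$. Define $a_w\ge0$ by
\[
|S_w|=N_w^{1/2}\bigl(q_E^{a_w/2}-q_E^{-a_w/2}\bigr).
\]
By \ref{finite}~Lemma, $a_w$ is the exponent of a finite Hecke algebra, so it can also be read from Lusztig series as in \cite[5.6]{BHS}.

When $S_w\ne0$ we put
\[
\Gamma_w=\begin{cases}\ph(S_w)\,\gamma_w^{-1}&\text{if }\vs_w=-1,\\ \ph(S_w)\,\ph(\tr\kappa(r_x))&\text{if }\vs_w=1.\end{cases}
\]
Here $x\in L_w$ is any vector with $w^{-1}f(x,x)\in\fo_E^\times$, and $r_x\in J^+$ acts as $-1$ on $Ex$ and as $1$ on its orthogonal complement in $V$. We will see in \ref{heis} that $\tr\kappa(r_x)$ is real, nonzero and independent of $x$. So, for $\vs_w=1$, the number $\Gamma_w$ is also the sign of $\sum_x\chi(-\frac12\sff(x,x))\tr\lambda(r_x)$, where $x$ runs over lifts of the anisotropic vectors of $\sV_w$.

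\subsection{}\label{main}
We can now state the main result.

\begin{Theorem}
Let $\rho$ be a self-dual cuspidal representation of a general linear group over $F$.
\begin{enumerate}
\item If the endo-class of $\rho$ is none of $\Theta_0^2,\dots,\Theta_l^2$, then $s_\pi(\rho)\le\frac12$.
\item If it is $\Theta_i^2$, then
\[
\{s_\pi(\rho),s_\pi(\rho')\}=\bigl\{\tfrac12(a_{w_0}+a_{w_1}),\ \tfrac12|a_{w_0}-a_{w_1}|\bigr\}.
\]
In a non-exceptional class, exactly one of these numbers is an integer.
\item Suppose moreover that the class is exceptional and that $a_{w_0}a_{w_1}\ne0$. Then $s_\pi(\rho)=\frac12(a_{w_0}+a_{w_1})$ if and only if $z(\rho)=\Gamma_{w_1}/\Gamma_{w_0}$.
\end{enumerate}
\end{Theorem}

If $a_{w_0}a_{w_1}=0$, the two reducibility points are equal and there is nothing to decide. For symplectic groups, part~(ii) is the result of \cite{BHS} with the signature characters made explicit. Part~(i) follows the route suggested in \cite[2.6]{BHS}.

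\section{Covers and Jacquet modules}\label{sec:covers}

\subsection{}\label{setup}
Keep the notation of \ref{classes}. Let $e_1,\dots,e_m$ be the standard basis of $W$, and let $W^*$ be an $E$-vector space with basis $e'_1,\dots,e'_m$. Give $Y=W\oplus W^*$ the $\epsilon$-hermitian form $f$ for which $W,W^*$ are totally isotropic and $f(e_j,e'_{j'})=\delta_{jj'}$, together with the form $h=\ell\circ f$.

Put $X=V\perp Y$, with classical group $G_X$, and let $\beta$ act on $Y$ as $\beta^i$. Let $P=MU$ be the stabilizer of $W$, where $M=\GL_F(W)\times G$, and let $MU^-$ be the stabilizer of $W^*$. We regard $E^\times\subset\GL_F(W)$ as a subgroup of $M$. Put
\[
J_M=\tilde J\times J,\qquad\lambda_M=\tilde\lambda\otimes\lambda.
\]

For admissible $w$, define an isometry $\bs_w$ which is trivial on $V$ and $E$-linear on $Y$ by
\[
\bs_we'_j=we_j,\qquad\bs_w(we_j)=\vs_we'_j.
\]
Then $\bs_w^2=\vs_w$ on $Y$. For $a\in E^\times$ we have $a\bs_wa^{-1}=\bs_{a\bar aw}$, and $\bs_{aw}=a\bs_w$ whenever $aw$ is admissible.

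Consider the self-dual lattice sequence on $Y$ formed by the $E^\times$-multiples of $\sum_j(\fo_Ewe_j+\fo_Ee'_j)$. Its sum with $\Lambda$, in the sense of \cite[1.1]{BHS}, defines with $\beta$ a maximal skew semisimple stratum in $\End_F(X)$. Let $\theta_w$ be the transfer of $\theta$ to this stratum. We write $H^1_w,J^1_w,J_w,\kappa_w$ for the associated groups and $p$-primary beta-extension. From now on the symbols $B,\fb_0,\fH^1,\fJ^1,\tH,\sH$ also refer to this stratum. The order $\fb_0$ contains $\bs_w$ and the projections $\one_V,\one_W,\one_{W^*}$.

We use the following standard properties (\cite[\S5]{S5}, \cite[\S1]{Bl}). The groups $H^1_w$ and $J^1_w$ have Iwahori decompositions, and $J_w\cap M=J_M$. The character $\theta_w$ is trivial on $H^1_w\cap U$ and $H^1_w\cap U^-$, and equals $\tilde\theta\otimes\theta$ on $H^1_w\cap M$. The space $\kappa_w^U$ of $(J^1_w\cap U)$-fixed vectors in $\kappa_w$ is irreducible under $J^1_w\cap M$. Finally, putting
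\[
\sZ=(J^1_w\cap U^-)/(H^1_w\cap U^-),
\]
the decomposition of $\kappa_w$ into eigenspaces for $J^1_w\cap U$ is
\begin{equation}\label{eq:eigen}
\kappa_w=\bigoplus_{x\in\sZ}x\cdot\kappa_w^U.
\end{equation}

\subsection{}\label{jacquet}
Let $\sg_w(g)$ be the signature of the permutation of $\sZ$ induced by $g\in J_M$. The second assertion below is \cite[3.10~Proposition]{BHS} in the symplectic case, and the proof is the same in general.

\begin{Lemma}
The group $J_w\cap U$ acts trivially on $\kappa_w^U$, and $J_M$ acts by $\sg_w\cdot(\tilde\kappa\otimes\kappa)$.
\end{Lemma}

\begin{proof}
Choose $t\in F^\times\subset M$ with $t(J_w\cap U)t^{-1}\subseteq H^1_w\cap U$. It intertwines the restriction of $\kappa_w$ to a pro-$p$ Sylow subgroup containing $J_w\cap U$. Hence $\kappa_w$ has a nonzero $(J_w\cap U)$-fixed vector. These vectors form a $(J^1_w\cap M)$-stable subspace of $\kappa_w^U$, so they fill it.

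By \cite[Proposition~1.20]{Bl} and \cite[Proposition~6.3]{S5}, $\kappa_w^U$ is a tensor product of two beta-extensions. By \eqref{eq:eigen}, the restriction of $\kappa_w$ to $J_M$ is $\mathbb C[\sZ]\otimes\kappa_w^U$. Both factors have $p$-power dimension, so $\sg_w\cdot\kappa_w^U$ has determinant of $p$-power order.
\end{proof}

\subsection{}\label{cover}
The finite group $J_w/J^1_w$ has a parabolic subgroup $\mathsf M\sN$, where $\mathsf M=\GL_m(k)\times J/J^1$ is the image of $J_M$ and $\sN$ is the image of $J_w\cap U$. Put
\[
\tau_w=\sg_w\cdot(\tilde\tau\otimes\tau),\qquad I_w=\Ind_{\mathsf M\sN}^{J_w/J^1_w}\tau_w.
\]
The algebra $\End(I_w)$ is spanned by $1$ and an element $\cT_w$ supported on the double coset of $\bs_w$. We normalize it so that
\[
(\cT_w+1)(\cT_w-q_E^{m\alpha_w})=0,\qquad\alpha_w\ge0.
\]
The following known result is our starting point.

\begin{Theorem}[Stevens, Miyauchi--Stevens, Blondel]
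Let $w,w'$ be admissible, with $v_E(w'/w)=1$.
\begin{enumerate}
\item There is a $G_X$-cover $(J_P,\lambda_P)$ of $(J_M,\lambda_M)$ such that $\cInd_{J_P}^{G_X}\lambda_P$ is isomorphic to $\cInd_{J_w}^{G_X}(\kappa_w\otimes I_w)$, and likewise for $w'$. Its Hecke algebra is generated by the images of $\cT_w$ and $\cT_{w'}$, subject only to their quadratic relations.
\item We have $\{s_\pi(\rho),s_\pi(\rho')\}=\{\frac12(\alpha_w+\alpha_{w'}),\frac12|\alpha_w-\alpha_{w'}|\}$.
\item If $\alpha_w\alpha_{w'}\ne0$ and $s=s_\pi(\rho)$ is the larger point, the two irreducible subquotients of $\rho\nu^s\rtimes\pi$ correspond to the characters of the Hecke algebra which send $(\cT_w,\cT_{w'})$ to $(-1,-1)$ and to $(q_E^{m\alpha_w},q_E^{m\alpha_{w'}})$.
\end{enumerate}
\end{Theorem}

The cover and its Hecke algebra are those of \cite[\S4, Theorem~B, \S6]{MS}. The isomorphisms in (i) express the compatibility of beta-extensions \cite[\S4]{S5}, and they give rise to the embeddings \cite[(7.3)]{S5} of the finite Hecke algebras. The twist by $\sg_w$ comes from \ref{jacquet}~Lemma and \cite[Proposition~1.20]{Bl}, as in \cite[3.12]{BHS}. Part (ii) is \cite[Proposition~3.12]{Bl}. For (ii) and (iii) in this generality, see also \cite[\S1.3]{BHS2}.

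Conjugation by $a\in E^\times$ carries the objects attached to $w$ to those attached to $a\bar aw$, and it acts trivially on $\mathsf M$. Since $v_E(a\bar a)$ can be any even integer, (ii) and (iii) apply to the pair $w_0,w_1$.

\subsection{}\label{orth}
One case needs a comment: $G$ special orthogonal and $W=F$. Then $\det\bs_w=-1$, and \ref{cover} must be read with $\bs_wj$ in place of $\bs_w$, where $j\in J^+\setminus J$.

It is more convenient to pass to the full orthogonal groups. The chosen extension of $\lambda$ to $J^+$ induces an extension of $\pi$ to $G^+$. Inducing the extended data gives extensions of $\rho\nu^s\rtimes\pi$ to $G_X^+$ and of $I_w$ to $J_w^+/J_w^1$. Since $\bs_w$ commutes with $J^+$, the extension of $I_w$ still has a two-dimensional endomorphism algebra, which must be the same as before. For $s>0$, the irreducible subrepresentation of $\rho\nu^s\rtimes\pi$ is unique, so it is stable under $G_X^+$. In this case, therefore, $G,J,J_w$ will from now on denote $G^+,J^+,J_w^+$.

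\subsection{}\label{positivity}
Suppose that $s=s_\pi(\rho)>0$, and let $\Pi$ be the irreducible subrepresentation of $\rho\nu^s\rtimes\pi$. It is square-integrable. Its unnormalized Jacquet modules $\Pi_U$ and $\Pi_{U^-}$ are irreducible, and $\Pi_U$ is the twist of $\rho\otimes\pi$ by a positive character. Each of them contains $\lambda_M$ exactly once. We denote isotypic subspaces by square brackets, and averaging over a compact group $K$ by $\pr_K$.

Let $w$ be admissible. The $\theta_w$-isotypic subspace of $\Pi$ is $\kappa_w\otimes\Sigma_w$, for a representation $\Sigma_w$ of $J_w/J^1_w$. Let $\Pi(w)$ be the space of vectors in $\Pi[\lambda_M]$ fixed by $J_w\cap U$ and by $H^1_w\cap U^-$. By \ref{jacquet}~Lemma,
\[
\Pi(w)=\kappa_w^U\otimes\Sigma_w^{\sN}[\tau_w].
\]
By \ref{cover}~Theorem~(i), the multiplicity of $\lambda_M$ in this space is at most $\dim\Hom_{J_P}(\lambda_P,\Pi)=1$.

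The group $(H^1_w\cap U^-)J_M(J_w\cap U)$ has an Iwahori decomposition. So, by Jacquet's lemma \cite[\S3.3]{Ca}, the projections $v\mapsto v_U$ and $v\mapsto v_{U^-}$ map $\Pi(w)$ onto $\Pi_U[\lambda_M]$ and $\Pi_{U^-}[\lambda_M]$. Both are therefore isomorphisms.

The operator $T_w=\pr_{J_w\cap U}\Pi(\bs_w)$ preserves $\Pi(w)$. By \ref{jacquet}~Lemma again, it factors there as
\begin{equation}\label{eq:factor}
T_w=A_w\otimes C_w,\qquad A_w=\pr_{J^1_w\cap U}\kappa_w(\bs_w),\quad C_w=\pr_{\sN}\Sigma_w(\bs_w).
\end{equation}
We use $v\mapsto v_U$ to view $T_w$ as an operator on $\Pi_U[\lambda_M]$, a space which does not depend on $w$.

\begin{Proposition}
For any admissible $w,w'$ there is a real number $c>0$ such that $T_{w'}=c\,\Pi_U(w'/w)\,T_w$.
\end{Proposition}

\begin{proof}
Let $\varphi_w:\Pi_U[\lambda_M]\to\Pi_{U^-}[\lambda_M]$ be the $J_M$-isomorphism given by $v_U\mapsto v_{U^-}$, for $v\in\Pi(w)$. Let $\bar\bs_w:\Pi_{U^-}\to\Pi_U$ be the map induced by $\Pi(\bs_w)$. Averaging over a subgroup of $U$ does not change the image of a vector in $\Pi_U$, so $T_w=\bar\bs_w\varphi_w$. Also $\bar\bs_{w'}=\Pi_U(w'/w)\bar\bs_w$. By Schur's lemma $\varphi_{w'}=c\varphi_w$ for a scalar $c$, and it remains to show that $c>0$.

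Fix an invariant inner product on $\Pi$, and an element $t\in F^\times\subset M$ which contracts $U$. Casselman's pairing \cite[\S4.2]{Ca} is a sesquilinear pairing between $\Pi_U$ and $\Pi_{U^-}$ such that
\[
(\Pi(t^n)v,v')=(\Pi_U(t^n)v_U,v'_{U^-})\qquad\text{for }v,v'\in\Pi\text{ and }n\gg0.
\]
Let $\zeta$ be the scalar by which $t$ acts on $\Pi_U$, and let $v\in\Pi(w)$. For large $n$, the vector $\Pi(t^n)v$ is $\lambda_M$-isotypic and fixed by $H^1_w\cap U^-$. So $\pr_{J_w\cap U}\Pi(t^n)v$ lies in $\Pi(w)$. Its image in $\Pi_U$ is $\zeta^nv_U$, so it equals $\zeta^nv$. It follows that $(\Pi(t^n)v,v)=\zeta^n(v,v)$, whence
\[
(v_U,\varphi_wv_U)=(v,v).
\]
Thus $(x,\varphi_wx)>0$ for every nonzero $x\in\Pi_U[\lambda_M]$. The same holds for $w'$, so $c>0$.
\end{proof}

\section{The signature characters}\label{sec:sign}

\subsection{}\label{formb}
Fix an admissible $w$, and write $\bs=\bs_w$ and $\vs=\vs_w$. By (A) we have $\sZ=\sZ_1\oplus\sZ_2$. Here $\sZ_1=\one_V\tH\one_W$, embedded by $\phi\mapsto\phi-\bar\phi$, and $\sZ_2$ is the skew part of $\one_{W^*}\tH\one_W$. Writing conjugation as a left action, define
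\[
\sfb(x,y)=\langle\bs x,y\rangle,\qquad x,y\in\sZ.
\]
This is a nondegenerate pairing on the $\mathbb F_p$-vector space $\sZ$. It satisfies
\begin{equation}\label{eq:b}
\sfb(y,x)=\sfb(x,\bs^2y)^{-1},\qquad\sfb(gx,y)=\sfb(x,g^*y),
\end{equation}
where $g\in J_M$ and $g^*=\bs g^{-1}\bs^{-1}$.

The element $-1\in\GL_F(W)$ is an isometry of $\sfb$ which acts by $-1$ on $\sZ_1$ and by $1$ on $\sZ_2$. So these two spaces are orthogonal. By \eqref{eq:b}, the pairing $\sfb$ is alternating on $\sZ_2$. On $\sZ_1$ it is alternating if $\vs=1$ and symmetric if $\vs=-1$.

\subsection{}\label{lattice}
The space $\sZ_1$ is the direct sum of the $k$-vector spaces $\sZ_{1,j}=\one_V\tH\one_{Ee_j}$, for $1\le j\le m$.

\begin{Lemma}
Suppose that $\vs=-1$. For each $j$ there is an $\fo_E$-lattice $L\subseteq L^\perp$ in $\mathcal V$ such that $\sZ_{1,j}\simeq L^\perp/L$ and $\sfb(x,x)=\psi(-2Q_w(x))$ on this space. In particular $\dim_k\sZ_{1,j}\equiv d_w\pmod2$.
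\end{Lemma}

\begin{proof}
Write $e=e_j$ and $e'=e'_j$. Identify $V\otimes_FE$ with $\Hom_F(Ee,V)$ by sending $v\otimes b$ to the map $ae\mapsto\ell(ab)v$. Then $\beta\otimes1-1\otimes\beta^i$ becomes $\phi\mapsto[\beta,\phi]$. So $\mathcal V$ is the quotient of $\Hom_F(Ee,V)$ by its intersection with $B$.

Let $(a_n)$ and $(a_n^\vee)$ be bases of $E/F$ which are dual for $\ell$. An endomorphism $T$ of $Ee$ has trace $\sum_nh(Ta_ne,\overline{a_n^\vee}e')$. Take $\phi=v\otimes b$ and $\phi'=v'\otimes b'$. Since $\bs^{-1}e'=-we$, we find
\begin{align*}
\tr(\bs\bar\phi'\phi)&=-\sum_nh\bigl(\phi(a_ne),\phi'(w\overline{a_n^\vee}e)\bigr)\\
&=-h(v,v')\sum_n\ell(a_nb)\,\ell(\bar wa_n^\vee\bar b')=-h(v,v')\,\ell(\bar wb\bar b').
\end{align*}
Hence, for all $\phi$ and $\phi'$,
\begin{equation}\label{eq:trace}
\tr(\bs\bar\phi'[\beta,\phi])=-\ell(\bar w\Phi(\phi,\phi')).
\end{equation}

Let $L$ be the image of $\fH^1\cap\Hom_F(Ee,V)$ in $\mathcal V$. As $\phi'$ runs over $\fH^1\cap\Hom_F(Ee,V)$, the element $\bs\bar\phi'$ runs over $\fH^1\cap\Hom_F(V,Ee)$. By \eqref{eq:trace} and (C), $L^\perp$ is therefore the image of $\fJ^1\cap\Hom_F(Ee,V)$. Since $\fJ^1\cap B=\fH^1\cap B$, we get $L^\perp/L\simeq\sZ_{1,j}$.

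Now let $x=\phi-\bar\phi$, so that $\bs x\bs^{-1}=-\phi\bs-\bs\bar\phi$. The block diagonal part of $[\bs x\bs^{-1},x]$ is $2\phi\bs\bar\phi-\bs\bar\phi\phi-\bar\phi\phi\bs$. As $\beta$ commutes with $\bs$, we obtain
\[
\tr\beta[\bs x\bs^{-1},x]=2\tr(\bs\bar\phi[\beta,\phi])=-2Q_w(\phi),
\]
and we conclude by (B).
\end{proof}

\subsection{}\label{signature}
We can now evaluate $\sg_w$ on the factors of $\mathsf M$ which affect $\End(I_w)$.

\begin{Proposition}
The character $\sg_w$ equals $\mu_w\circ\det$ on $\GL_m(k)$, and it is trivial on $\sG_w$.
\end{Proposition}

\begin{proof}
The signature of a linear automorphism of a vector space over a finite field of odd order is the quadratic character of its determinant \cite[3.11~Lemma]{BHS}. An automorphism which is self-adjoint for a nondegenerate alternating form has square determinant, as one sees from Pfaffians. It is therefore an even permutation. Let $u\in E$ be a root of unity of order $q_E-1$.

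Suppose first that $k=k_\circ$. It is enough to evaluate $\sg_w$ at $g=\operatorname{diag}(u,1,\dots,1)$. We have $g^*=g$. So $g$ is even on $\sZ_2$, and also on $\sZ_1$ if $\vs=1$. If $\vs=-1$, then $g$ acts by $u^{-1}$ on $\sZ_{1,1}$ and trivially on the other $\sZ_{1,j}$. Its signature is then $\omega(u)^{d_w}$, by \ref{lattice}~Lemma.

Suppose next that $k\ne k_\circ$. Then $m$ is odd, so it is enough to evaluate $\sg_w$ at the scalar $u$. On $\sZ_1$ we get $\omega(u)^{md_w}$, and we must show that $u$ is even on $\sZ_2$. Its inverse acts by $x\mapsto\bar uxu$. Decompose the $k$-bimodule $\one_{W^*}\tH\one_W$ into the spaces
\[
D_\sigma=\{x\mid xa=\sigma(a)x\text{ for all }a\in k\},\qquad\sigma\in\operatorname{Gal}(k/\mathbb F_p).
\]
The involution exchanges $D_\sigma$ and $D_{\sigma^{-1}}$. On $D_\sigma$, the element $u^{-1}$ acts by the scalar $\bar u\sigma(u)$, which is a square in $k^\times$. There are three cases.
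\begin{itemize}
\item If $\sigma^2\ne1$, the skew part of $D_\sigma\oplus D_{\sigma^{-1}}$ is isomorphic to $D_\sigma$, so $u$ is even on it.
\item If $\sigma$ has order two, then $\sigma(a)=\bar a$ and the involution is $k$-linear on $D_\sigma$. The skew part is a $k$-vector space, so $u$ is even on it.
\item The skew part of $D_1$ is the subspace of $\sZ_2$ fixed by the elements of norm one in $k^\times$, since these generate $k$ over $\mathbb F_p$. They form a group of isometries of $\sfb$ of order prime to $p$, so this subspace is nondegenerate. On it, $u$ acts in the same way as $u^*=\bar u$. Hence $u$ is self-adjoint, and so even.
\end{itemize}

Finally, $\sG_w$ acts trivially on $\sZ_2$. On $\sZ_1$ it acts $k$-linearly and preserves $\sfb$. If $\vs=1$, then $\sfb$ is alternating and the determinant over $\mathbb F_p$ is $1$. If $\sG_w$ is symplectic, it is generated by elements of order $p$, which are even. If $k\ne k_\circ$, then \eqref{eq:b} shows that $\sfb$ comes from a hermitian form on $\sZ_1$. The determinant over $k$ then has norm one, so it is a square.
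\end{proof}

\subsection{}\label{nonexc}
Suppose that the class is not exceptional. Then $\alpha_w$ can be computed in the identity component of the finite classical group which has $\GL_m(k)\times\sG_w$ as a Levi subgroup (\cite[\S6.3]{MS}; see also \cite[5.3--5.4]{BHS}). By the proposition, the inducing representation there is $(\tilde\tau\otimes\mu_w\circ\det)\otimes\tau$. Lusztig's formula, in the form given in \cite[\S7]{LS} and \cite[5.6]{BHS}, yields
\[
\alpha_w=b_w+\tfrac12=a_w.
\]
With \ref{cover}~Theorem~(ii), this proves \ref{main}~Theorem~(ii) for these classes. Indeed the two points are $\frac12(b_{w_0}+b_{w_1}+1)$ and $\frac12|b_{w_0}-b_{w_1}|$, and exactly one of them is an integer.

\section{The exceptional classes}\label{sec:exc}

In this section $k=k_\circ$, $W=Ee$ and $W^*=Ee'$. We compute the three ingredients of \ref{positivity}~Proposition: the action of $\delta$, the operator $C_w$ and the trace of $A_w$.

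\subsection{}\label{root}
The representation $\rho$ is induced from an extension $\hat\lambda$ of $\tilde\lambda$ to $E^\times\tilde J$.

\begin{Lemma}
The operator $\hat\lambda(\delta)$ is the scalar $z(\rho)$, and $z(\rho')=-z(\rho)$.
\end{Lemma}

\begin{proof}
Passing from $\rho$ to $\rho'$ twists $\hat\lambda$ by the unramified quadratic character of $E^\times$. As $v_E(\delta)$ is odd, the second assertion follows from the first. The first is clear if $i=0$, so let $i>0$.

Let $\mathfrak A$ be the order in $\End_F(W)$ defined by the $\fo_E$-lattices in $W$, with unit groups $U^j=U^j(\mathfrak A)$. The integer $n=-v_E(\delta)$ is odd. So $U^{(n+1)/2}$ acts on $\hat\lambda$ by the character $y\mapsto\psi(\tr\delta(y-1))$. Let $\Xi$ be the representation of the normalizer of $\mathfrak A$ induced from $\hat\lambda$. By \cite{Bu}, the nonabelian Gauss sum
\[
\sum_{g\in\delta U^0/U^{n+1}}\Xi(g)^{-1}\psi(\tr g)
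\]
is a scalar with phase $\varepsilon(\frac12,\rho,\psi)$.

Apply this operator to a vector $v$ in the space of $\hat\lambda$. The coset $U^{(n+1)/2}g$ contributes
\[
\psi(\tr g)\,\Xi(g)^{-1}v\ \sum_{y\in U^{(n+1)/2}/U^{n+1}}\psi\bigl(\tr(y-1)(g-\delta)\bigr).
\]
This vanishes unless $g\in U^{(n+1)/2}\delta$. So the Gauss sum sends $v$ to a positive multiple of $\psi(\tr\delta)\hat\lambda(\delta)^{-1}v$. Since $\bar\delta=-\delta$, we have $\psi(\tr\delta)=1$. As $\hat\lambda$ is unitary, the lemma follows.
\end{proof}

\subsection{}\label{finite}
Let $w\in\{w_0,w_1\}$. For any representation $\Sigma$ of $J_w/J^1_w$, the operator $C_w=\pr_\sN\Sigma(\bs_w)$ on $\Sigma^\sN[\tau_w]$ is given by the action of $c_w\cT_w$ on the multiplicity space. The constant $c_w\ne0$ does not depend on $\Sigma$.

\begin{Lemma}
We have $\alpha_w=a_w$. If $a_w\ne0$, then $c_w\sim S_w$.
\end{Lemma}

\begin{proof}
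We work in the isometry group of $k\se\oplus\sV_w\oplus k\se'$, where $\se,\se'$ are the images of $we,e'$. We have $\sff(\se,\se')=1$ and $\sff(\se',\se)=\vs$, while $\bs\se'=\se$ and $\bs\se=\vs\se'$. The group $\bs^{-1}\sN\bs$ consists of the maps
\[
n(x,y):\quad\se\mapsto\se+x+y\se',\qquad v\mapsto v-\sff(x,v)\se'\ \ (v\in\sV_w),\qquad\se'\mapsto\se',
\]
with $x\in\sV_w$, $y\in k$ and $\sff(x,x)+(1+\vs)y=0$. In particular $|\sN|=N_w$. Put $\chi_w=\chi\mu_w$. By \ref{signature}~Proposition, $k^\times\times\sG_w$ acts on $\tau_w$ through $\chi_w\otimes\tau$. Therefore
\[
N_wC_w^2=\chi_w(\vs)\sum_{x,y}\pr_\sN\Sigma(n(x,y)).
\]

The term $(x,y)=(0,0)$ is the identity. If $y=0$ and $x\ne0$, then $x$ is isotropic and $n(x,y)$ lies in the intermediate parabolic double coset. Such a term vanishes by the cuspidality of $\tau$. (The stabilizer of $kx$ in $\sG_w$ has a nontrivial unipotent radical, because $\sV_w$ is not an orthogonal hyperbolic plane.)

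If $y\ne0$, then $n(x,y)\in\sN\bs(a,g)\sN$ for some $(a,g)\in k^\times\times\sG_w$. Looking at the image of $\se$ gives $a=\vs y$. For $v\in\sV_w$, the image of $v+t\se$ is orthogonal to $\se$ exactly when $t=y^{-1}\sff(x,v)$, and it is then congruent to $v+tx$ modulo $k\se$. So $g=g_{x,y}$.

The operator $\sum_{y\ne0}\chi_w(y)\tau(g_{x,y})$ commutes with $\tau$, so it is the scalar $S_w$. We obtain
\[
N_wC_w^2=S_wC_w+\chi_w(\vs).
\]
On the two constituents of $I_w$, the operator $C_w$ takes the distinct values $c_wq_E^{\alpha_w}$ and $-c_w$. These are therefore the roots of the equation, that is,
\[
N_wc_w^2q_E^{\alpha_w}=\chi_w(\vs),\qquad N_wc_w(q_E^{\alpha_w}-1)=S_w.
\]
Both assertions follow.
\end{proof}

With \ref{cover}~Theorem~(ii), this completes the proof of \ref{main}~Theorem~(ii).

\subsection{}\label{weilchar}
The next lemma is a case of the character formula for the finite Weil representation \cite{Ge}. We include a proof, to show how the $p$-primary normalization enters. It applies to any maximal skew semisimple stratum, with the notation of \ref{strata} and \ref{types}. In this paragraph and the next, dimensions of subspaces of $\tH$ are taken over $\mathbb F_p$.

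\begin{Lemma}
Let $g\in J^+$ satisfy $g^4=1$. Let $\sH_+,\sH_-,\sH_4$ be the subspaces of $\sH$ on which $g=1$, $g=-1$, $g^2=-1$ respectively. Then
\[
\tr\kappa(g)=|\sH_+|^{1/2}\,\leg{-1}^{\frac12\dim\sH_-}\,\leg{-2}^{\frac12\dim\sH_4}.
\]
\end{Lemma}

\begin{proof}
The three subspaces are mutually orthogonal, so $\eta$ is the tensor product of three Heisenberg representations. Since $p$ is odd, $g$ acts trivially on the first Heisenberg group and $g^2$ acts trivially on the second. All three representations have odd dimension. So $g$ is implemented on the second by an operator $R_-$ with $R_-^2=1$, and on the third by an operator $R_4$ with $R_4^4=1$, both of determinant $1$.

The determinant of $\kappa(g)$ is a fourth root of unity of $p$-power order, so it is $1$. Hence $\kappa(g)=1\otimes R_-\otimes R_4$.

The endomorphism algebra of a Heisenberg representation is a sum of lines indexed by the underlying symplectic space. So an operator $R$ of finite order which implements an automorphism without nonzero fixed vector has $|\tr R|^2=1$. This applies to $R_-$ and to $R_4,R_4^2,R_4^3$.

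Let $d$ be the size of $R_-$. The multiplicity of its eigenvalue $-1$ is $(d\pm1)/2$ and is even. Thus $\tr R_-=(-1)^{(d-1)/2}$.

Let $d=4j+\sigma$, with $\sigma=\pm1$, now be the size of $R_4$. By orthogonality of characters, the multiplicities $n_\zeta$ of its eigenvalues satisfy $\sum n_\zeta^2=(d^2+3)/4$, that is, $\sum(n_\zeta-j)^2=1$. So $n_\zeta=j$ except for one eigenvalue $\zeta_0$, which has multiplicity $j+\sigma$. The condition $\det R_4=1$ gives $\zeta_0=(-1)^j$. Hence $\tr R_4=\sigma(-1)^j$, which is the Jacobi symbol $\bigl(\frac{-2}{d}\bigr)$.
\end{proof}

\subsection{}\label{heis}
We return to the operator $A_w$ of \eqref{eq:factor}.

\begin{Proposition}
If $\vs_w=-1$, then $\tr A_w\sim\gamma_w^{-1}$. If $\vs_w=1$ and $\sV_w\ne0$, then $\tr\kappa(r_x)$ is real, nonzero and independent of $x$, and $\tr A_w\sim\tr\kappa(r_x)$.
\end{Proposition}

\begin{proof}
Write $\pr=\pr_{J^1_w\cap U}$, and omit $\kappa_w$ from the notation for operators. By \eqref{eq:eigen},
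\[
\tr\kappa_w(\bs)=\sum_{x\in\sZ}\tr(\pr\,x^{-1}\bs x\,\pr),
\]
where we take representatives $x\in J^1_w\cap U^-$. Put $y=\bs x\bs^{-1}$, an element of $J^1_w\cap U$. As operators,
\[
x^{-1}\bs x=x^{-1}y\bs=\langle y,x\rangle\,y\,\bs\,(\bs^{-1}x^{-1}\bs).
\]
Both $y$ and $\bs^{-1}x^{-1}\bs$ are absorbed by $\pr$. Hence
\begin{equation}\label{eq:trA}
\tr\kappa_w(\bs)=\tr A_w\cdot\sum_{x\in\sZ}\sfb(x,x).
\end{equation}
We have $\sH=\sZ\oplus\bs\sZ\oplus\sH_W\oplus\sH_V$. Here $\sH_V$ is the space $J^1/H^1$ for $V$, on which $\bs$ acts trivially, and $\sH_W\simeq\one_W\tH\one_W$ via $a\mapsto a-\bar a$. The space $\sH_W$ is nondegenerate, so it has even dimension.

Suppose that $\vs=-1$, and apply \ref{weilchar}~Lemma to $\bs$. We have $\sH_4=\sZ_1\oplus\bs\sZ_1$, and
\[
\dim\sH_-=\dim\sZ_2+\dim\sH_{W,-},
\]
where $\sH_{W,-}=\sH_W\cap\sH_-$. On $\one_W\tH\one_W$, the element $\bs$ acts by $a\mapsto-\bs\bar a\bs^{-1}$. If we write $a=\bs x$ with $x\in\one_{W^*}\tH\one_W$, this is the map $\bs x\mapsto\bs\bar x$. So $\sZ_2\simeq\sH_{W,-}$. The latter space is nondegenerate, so $\dim\sH_-$ is divisible by $4$. Therefore
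\[
\tr\kappa_w(\bs)\sim\leg{-2}^{\dim\sZ_1}.
\]
On the other hand, $\sfb$ is alternating on $\sZ_2$. So \ref{lattice}~Lemma and \eqref{eq:gauss} give
\[
\sum_{x\in\sZ}\sfb(x,x)\sim\sum_{x\in L^\perp/L}\psi(-2Q_w(x))\sim\leg{-2}^{\dim\sZ_1}\gamma_w.
\]
Now \eqref{eq:trA} gives $\tr A_w\sim\gamma_w^{-1}$.

Suppose that $\vs=1$. Then $\sfb$ is alternating, so $\tr A_w\sim\tr\kappa_w(\bs)$. Write $\bs=1-2\mathbf p$ and $r_x=1-2\mathbf p_x$. Here $\mathbf p,\mathbf p_x\in\fb_0$ are the orthogonal projections onto $E(we-e')$ and $Ex$. The $(-1)$-eigenspace of $\bs$ in $\sH$ is isomorphic to $\mathbf p\tH(1-\mathbf p)$. That of $r_x$ in $\sH_V$ is isomorphic to $\mathbf p_x\tH(\one_V-\mathbf p_x)$.

The images of $\mathbf p,\mathbf p_x,\one_W,\one_{W^*}$ in $\fb_0/\fb_1$ are idempotents of rank one in the same simple factor $\End_k(k\se\oplus\sV_w\oplus k\se')$. They are therefore conjugate, and
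\[
\dim\mathbf p\tH(1-\mathbf p)=\dim\mathbf p_x\tH(1-\mathbf p_x)=\dim\mathbf p_x\tH(\one_V-\mathbf p_x)+2\dim\sH_W.
\]
So the dimension of the $(-1)$-eigenspace of $r_x$ in $\sH_V$ does not depend on $x$, and it is congruent modulo $4$ to that of $\bs$ in $\sH$. Applying \ref{weilchar}~Lemma to $\kappa(r_x)$ and to $\kappa_w(\bs)$ finishes the proof.
\end{proof}

\subsection{}
We prove \ref{main}~Theorem~(iii). Assume that $a_{w_0}a_{w_1}\ne0$. Let $\rho$ be the member of the class with the larger reducibility point, and take $\Pi$ as in \ref{positivity}.

By \ref{cover}~Theorem~(iii), the eigenvalues of $\cT_{w_0}$ and $\cT_{w_1}$ attached to $\Pi$ have the same sign $\sigma$. By \ref{finite}~Lemma, $C_w$ is then a scalar with phase $\sigma\ph(S_w)$, for $w=w_0,w_1$. Combining \eqref{eq:factor} with \ref{heis}~Proposition, we get
\[
\tr T_w\sim\sigma\,\Gamma_w\qquad(w=w_0,w_1).
\]
By \ref{root}~Lemma, $\delta=w_1/w_0$ acts on $\Pi_U[\lambda_M]$ by a positive multiple of $z(\rho)$. Taking traces in \ref{positivity}~Proposition gives $\Gamma_{w_1}=z(\rho)\Gamma_{w_0}$. Since $z(\rho')=-z(\rho)$, this equation characterizes $\rho$ in its class. \qed

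\subsection{}
It remains to prove \ref{main}~Theorem~(i). Let $\rho$ be any self-dual cuspidal representation of $\GL_F(W)$. By \cite[\S4.1]{MS} (see \cite[3.5]{BHS}), there is a skew semisimple character on $X=V\perp(W\oplus W^*)$ with the following properties: its restrictions to $W$ and $V$ underlie types for $\rho$ and $\pi$, and $W\oplus W^*$ lies in a single block $X^i$. The results above apply to these data, the only new feature being that $V\cap X^i$ may be zero while $\beta^i\ne0$.

If $\beta^i=0$ or $V\cap X^i\ne0$, then $\rho$ has endo-class $\Theta_j^2$ for some $j$, because the $\Theta_j$ depend only on $\pi$. Otherwise $E\ne E_\circ$ and $\sV_{w_0}=\sV_{w_1}=0$. In a non-exceptional class we then have $a_{w_0}=a_{w_1}=\frac12$. In an exceptional class, one of $w_0,w_1$ has $\vs_w=1$, so that $S_w=0$ and $a_w=0$. The other has $|S_w|\le q_E-1$, so that $a_w\le1$. In both cases $s_\pi(\rho)\le\frac12$. \qed

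\section{Langlands parameters and ramification}\label{sec:LLC}

\subsection{}\label{moeglin}
Assume that $G$ is quasi-split. Let $\phi_\pi$ be the representation of $W_F\times\mathrm{SL}_2(\mathbb C)$ obtained from the Langlands parameter of $\pi$ through the standard representation of the dual group. It is self-dual, with a sign (or parity) which depends only on $G$. Write $\sigma_\rho$ for the parameter of $\rho$, and $\mathrm{St}_j$ for the irreducible representation of $\mathrm{SL}_2(\mathbb C)$ of dimension $j$.

We quote the following criterion from \cite{Mo} (see also \cite[\S3]{Xu}) in characteristic zero. In characteristic $p$ we quote it from \cite[\S7]{GL}, and $\phi_\pi$ is the parameter constructed there.

\begin{Theorem}[M\oe glin, Gan--Lomel\'i]
We have $\phi_\pi=\bigoplus_{(\rho,j)\in\Jord(\pi)}\sigma_\rho\otimes\mathrm{St}_j$. If $\rho$ is self-dual, and of even degree when $G$ is orthogonal, then $s_\pi(\rho)$ is an integer if and only if $\sigma_\rho$ has the same sign as $\phi_\pi$.
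\end{Theorem}

\subsection{}\label{parameter}
When $G$ is orthogonal, the non-exceptional classes have even degree. So the criterion and \ref{main}~Theorem together give the following.

\begin{Corollary}
Let $G$ be quasi-split. Then
\[
\phi_\pi=\bigoplus_\rho\sigma_\rho\otimes\bigl(\mathrm{St}_{2s_\pi(\rho)-1}\oplus\mathrm{St}_{2s_\pi(\rho)-3}\oplus\cdots\bigr),
\]
where $\rho$ runs over the self-dual cuspidal representations of endo-class $\Theta_i^2$, for $0\le i\le l$, and terms of index $\le0$ are omitted. In each inertial class, the two numbers $\frac12|a_{w_0}\pm a_{w_1}|$ are assigned as follows.
\begin{enumerate}
\item In a non-exceptional class, exactly one member has a parameter of the same sign as $\phi_\pi$, and it receives the number which is an integer.
\item In an exceptional class, if the numbers differ, the member with $z(\rho)=\Gamma_{w_1}/\Gamma_{w_0}$ receives the larger one.
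\end{enumerate}
\end{Corollary}

The Langlands correspondence for general linear groups preserves root numbers. For $i>0$, rule~(ii) can therefore be read directly on the Galois side, where it says that $\varepsilon(\frac12,\sigma_\rho,\psi)=\Gamma_{w_0}/\Gamma_{w_1}$.

\subsection{}\label{wild}
The Ramification Theorem of Bushnell and Henniart \cite[8.2]{BH} attaches to an endo-class $\Theta$ a $W_F$-orbit of irreducible representations of wild inertia. Let $[\gamma(\Theta)]$ be the sum of the members of this orbit. The following is due to \cite{BHS} for symplectic groups in characteristic zero. It is a step towards the conjecture of \cite{KSS} on wild parameters.

\begin{Corollary}
Let $G$ be quasi-split. The restriction of $\phi_\pi$ to wild inertia is the sum of a multiple of the trivial representation and of
\[
\bigoplus_{i=1}^l\frac{\dim_FV^i}{[F[\beta^i]:F]}\,[\gamma(\Theta_i^2)].
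\]
\end{Corollary}

\begin{proof}
Fix $i>0$. A representation $\rho$ of endo-class $\Theta_i^2$ and degree $m[E:F]$ contributes $m\lfloor s_\pi(\rho)^2\rfloor$ copies of $[\gamma(\Theta_i^2)]$. By \ref{main}~Theorem~(i), it suffices to show that these numbers add up to $\dim_EV^i$.

This is the count made in \cite[5.8--5.9]{BHS}. That count uses only the formula of \ref{main}~Theorem~(ii) and Lusztig's values for the exponents $a_w$, and it holds for arbitrary quadratic twists $\mu_w$. It covers the two possibilities for the pair $\sG_{w_0},\sG_{w_1}$ when $i>0$: two unitary groups, or an orthogonal and a symplectic group. It therefore applies here unchanged.
\end{proof}

\subsection{}
We end with two examples, for $G=\mathrm{Sp}_{2N}(F)$. Write $(\ ,\ )$ for the Hilbert symbol of $F$.

First suppose only that $V^0=0$, and put $D=(-1)^N\det\beta$. For $i=0$, the form $\Phi$ is symmetric of dimension $2N$ and discriminant $D$, so $\mu_w=\omega^{v_F(D)}$. Both sums $S_w$ equal $q_F-1$ if $\chi=\mu_w$, and both vanish otherwise. In the first case $a_{w_0}=a_{w_1}=1$, and
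\[
\Gamma_{w_1}/\Gamma_{w_0}=\gamma_1/\gamma_\delta=(\delta,D).
\]
So the only character of $F^\times$ in $\Jord(\pi)$ is $(\,\cdot\,,D)$, and it occurs only with $j=1$.

Suppose further that $l=N$ and that each $E^i=F[\beta^i]$ is ramified quadratic over $F$, with no condition on the depths. Put $D_i=(\beta^i)^2$, so that $D=\prod D_i$. Let $t_i$ be the sign of the trace of $\lambda$ at the element which is $-1$ on $V^i$ and $1$ on the other blocks.

Fix $i$, and write $f(x,y)=c\beta^ix\bar y$ on $V^i\simeq E^i$, with $c\in F^\times$. Then $\sV_{w_0}=0$, the space $\sV_{w_1}$ is a line, and $\mu_{w_0}=\omega$. The only contribution to $\Jord(\pi)$ comes from $\chi=\omega$, for which $a_{w_0}=a_{w_1}=1$, $S_{w_0}>0$ and $\Gamma_{w_1}=t_i\,(D_i,-c)$. Modulo norms,
\[
\det\Phi=-c\prod_{j\ne i}(D_i-D_j).
\]
By \eqref{eq:gamma} and the relation $\gamma_{E^i}^2=(D_i,-1)$, the block $(\rho_i,1)$ of endo-class $\Theta_i^2$ is the one with
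\[
\varepsilon(\tfrac12,\rho_i,\psi)=t_i\,\gamma_{E^i}^{-1}\prod_{j\ne i}(D_i,D_j-D_i).
\]

This permits an independent check. The character $(\,\cdot\,,D)$ has root number $\prod_i\gamma_{E^i}\prod_{i<j}(D_i,D_j)$, and
\[
(D_i,D_j-D_i)(D_j,D_i-D_j)=(D_i,D_j).
\]
So the root number of $\phi_\pi$ is $\prod_it_i$, which is the value of the central character of $\pi$ at $-1$. This agrees with the formula proved by Lapid \cite{La} for generic representations.

\end{document}
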